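\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\step}[1]{\medskip\noindent\underline{\bf #1}\par\nopagebreak\noindent}

\title{The Isometric Embedding Problem in a Spacetime}
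\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth Riemannian metric on a closed orientable surface, of any genus, is induced by a smooth spacelike embedding into Minkowski space $\R^{3,1}$, and into any other four dimensional spacetime. The embedding can be taken uniformly close to any given spacelike embedding. In the first part of the paper we prove an openness theorem with compactly supported corrections. In the second part we construct explicit solutions of a limiting problem, starting from sections of a light cone. In the final part we assemble these solutions over a closed surface. The argument also shows that every $C^1$ isometric embedding into a spacetime is a $C^1$ limit of smooth ones.
\end{abstract}

\tableofcontents

\section{Introduction}
The Weyl problem \cite{We} asks for an isometric embedding of a positively curved 2-sphere into $\R^3$. It was solved for smooth metrics by Nirenberg \cite{Ni} and Pogorelov \cite{Po}, and Pogorelov went on to treat hyperbolic space and other Riemannian targets. In these theorems convexity makes the equations elliptic. It also restricts both the metric and the topology of the surface.

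In general relativity, isometric embeddings supply the reference against which the energy of a spacelike surface is measured. Brown-York \cite{BY} and Liu-Yau \cite{LY} take the reference surface in $\R^3$. Wang-Yau \cite{WY} take it in Minkowski space, and Chen-Wang-Wang-Yau \cite{CWWY} in a static spacetime. The mass of Alaee-Khuri-Yau \cite{AKY} allows surfaces of positive genus, and an isometric embedding into $\R^{3,1}$ is part of its data. These definitions raise the question of which closed Riemannian surfaces occur in a given four dimensional spacetime.

For spheres in Minkowski space the answer is classical. Every metric occurs on a cross-section of the light cone, by uniformization and an observation of Brinkmann \cite{Br}, and also in a hyperboloid, by Pogorelov's theorem. Building on work of Li-Wang \cite{LW}, Roesch \cite{Ro} studied the problem within a Null Cone of a curved spacetime. He proved openness for convex Null Cones. Under decay assumptions at infinity, he then showed that any metric on $\mathbb{S}^2$ embeds after multiplication by a large constant. These results all concern spheres, and all place the surface in a three dimensional geometry in which it is convex.

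Without convexity, the known results for Lorentzian targets give up dimension, regularity or the conformal factor. Greene \cite{Gre} and Clarke \cite{Cl} embed into flat spaces of high dimension. The $C^1$ theory of Nash \cite{N1} and Kuiper \cite{Ku} was extended to indefinite targets by Gromov \cite{Gro} and Boukholkhal \cite{Bo1}, and Boukholkhal \cite{Bo2} also obtained smooth conformal embeddings of closed orientable surfaces. For Euclidean targets, Gromov \cite{Gro} constructed smooth isometric immersions of closed surfaces into $\R^5$, and a recent preprint of OpenAI \cite{OAI} lowers this to $\R^4$. That gives immersions into the five dimensional Minkowski space. We know of no earlier theorem that treats arbitrary smooth metrics of positive genus in $\R^{3,1}$, or arbitrary smooth metrics on $\mathbb{S}^2$ in a general spacetime.

In this paper we show that a four dimensional spacetime places no restriction on the metric of a closed orientable spacelike surface. If the surface may leave the Null Cone, by an arbitrarily small distance, then the convexity, the decay, the rescaling and the restriction to genus zero in \cite{Ro} all become unnecessary.

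\subsection{Initial Setup and Main Results}
A \textit{spacetime} $(\M,g)$ is a smooth, oriented and time-oriented Lorentzian four-manifold. We assume no field equation, energy condition, causality condition or completeness. Throughout, $\Sigma$ is a closed oriented surface, $\gamma$ is a smooth Riemannian metric on $\Sigma$, and smooth means $C^\infty$. A map $f:\Sigma\to\M$ is \textit{spacelike} if $f^\star g$ is Riemannian, and \textit{isometric} if $f^\star g=\gamma$. The following four results are proved in Section 5.4.

\begin{theorem}\label{T1}
Let $f:\Sigma\to\M$ be a smooth spacelike embedding and $\gamma$ any smooth Riemannian metric on $\Sigma$. Then every $C^0$ neighborhood of $f$ contains a smooth embedding $F$ with
$$F^\star g=\gamma,$$
which is isotopic to $f$ through spacelike embeddings. The same holds for immersions, with regular homotopy in place of isotopy.
\end{theorem}

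No inequality between $f^\star g$ and $\gamma$ is assumed. For example, every metric on $\mathbb{S}^2$ is realized by a smooth sphere surrounding a given Schwarzschild or Kerr black hole.

\begin{corollary}\label{C1}
Every closed orientable Riemannian surface has a smooth isometric embedding into every nonempty open subset of every Lorentzian four-manifold, and in particular into $\R^{3,1}$.
\end{corollary}

This includes all flat tori and all closed orientable hyperbolic surfaces. The dimension is optimal: $\R^{2,1}$ contains no closed spacelike surface, since its projection to $\R^2$ would be a local diffeomorphism. The approximation can also be made in $C^1$.

\begin{theorem}\label{T2}
Every $C^1$ isometric immersion $(\Sigma,\gamma)\to(\M,g)$ is a $C^1$ limit of smooth isometric immersions. Consequently, every $C^1$ isometric embedding is a $C^1$ limit of smooth isometric embeddings.
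\end{theorem}

This allows us to make the reference surface bound a spacelike region.

\begin{corollary}\label{C2}
For every $(\Sigma,\gamma)$ and $0<\epsilon<1$ there are a smooth embedding $h:\Sigma\to\R^3$ and a function $t\in C^\infty_c(\R^3)$ with $\|t\|_{C^1}<\epsilon$, such that $(t\circ h,h):\Sigma\to\R^{3,1}$ is isometric. In particular, $(\Sigma,\gamma)$ is the boundary of a smooth compact spacelike hypersurface in Minkowski space.
\end{corollary}

Our embeddings oscillate at small scales, and we do not control the causal character of their mean curvature vector. We therefore make no claim about the further admissibility conditions in the positivity theorems of \cite{WY,AKY}.

The proof in \cite{OAI} adds positive tensors of rank one to the induced metric, one at a time. This does not carry over to a Lorentzian normal plane. There, a corrugation whose crests have direction $e$ lengthens the surface if the second fundamental form $A(e,e)$ is timelike, shortens it if $A(e,e)$ is spacelike, and has no effect if $A(e,e)$ is null. We proceed in three parts instead.

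In Sections 2 and 3 we show that both signs are available wherever the two null second fundamental forms are linearly independent. Small changes of the metric can then be realized with compact support. Isolated points where one of the two forms vanishes are handled by the linearized embedding operator of \cite{LW,Ro}. In Section 4 we solve a limiting problem explicitly. We obtain a family of doubly periodic surfaces that grows out of a section of the light cone, together with caps for the points at which a periodic pattern cannot be continued. In Section 5 we lay these solutions over $\Sigma$ along a meromorphic function, and remove the remaining error by openness.

Several tools come from earlier work. The approximate solution of the linearized equation on oscillating modes, the lacunary phases, and the smoothing iteration with increasing accuracy appear for $\R^4$ in \cite{OAI}. They descend from Nash \cite{N1,N2} and K\"all\'en \cite{Ka}. Our limiting problem is a Lorentzian form of the von K\'arm\'an system, whose relation to isometric immersions is studied in \cite{LP,IL}. The caps at poles follow the idea of Cohn-Vossen's nonrigid surfaces of revolution \cite{CV}. We prove the versions that we need.

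\section{The Linearized Isometric Embedding Problem}
\subsection{The model problem}
We write points of $\R^2\times\R^4$ as $(x,w,\psi)$, with $x,w\in\R^2$ and $\psi=(p,q)\in\R^2$. The $\psi$-plane carries the Lorentzian product
$$\langle\psi,\psi'\rangle=\tfrac12(pq'+p'q).$$
Products of 1-forms are symmetrized, so $dp\,dq=\frac12(dp\otimes dq+dq\otimes dp)$. We denote by $B_r\subset\R^2$ the open disc of radius $r$ about the origin.

Let $U\subset\R^2$ be open, and let $\sigma$ be a smooth symmetric 2-tensor on $U\times\R^4$ of arbitrary rank and signature. For $u=(w,\psi):U\to\R^4$ with graph map $\hat u(x)=(x,u(x))$, we put
$$\G_\sigma(u)=\hat u^\star\sigma.$$
We call $\sigma$ a \textit{model tensor} if
\begin{equation}\label{model}
\sigma=2\,dx\cdot dw+dp\,dq-2\langle B,\psi\rangle-H,
\end{equation}
where $H$ is a constant symmetric form in $dx$ and $B$ is a pair of such forms. In this case
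\begin{equation}\label{modelG}
\G_\sigma(u)=2\Sym Dw+dp\,dq-2\langle B,\psi\rangle-H,
\end{equation}
and we call $A=(\chi,\chib)=B+D^2\psi$ the \textit{second fundamental form} of $u$. Lemma \ref{blowup} will show that model tensors arise by magnifying a spacetime about a spacelike surface.

\begin{definition}\label{regular}
Let $\sigma$ be a model tensor and $u:U\to\R^4$ smooth. A point of $U$ is of
\begin{itemize}
\item type I, if $\chi,\chib$ are linearly independent there;
\item type II, if they are linearly dependent and both nonzero;
\item type III, if one of them vanishes and the other is nondegenerate.
\end{itemize}
We call $u$ regular if every point is of one of these types, and the points of types II and III have no accumulation point in $U$.
\end{definition}

For general $\sigma$, Taylor's theorem gives
\begin{equation}\label{taylor}
\G_\sigma(u+v)=\G_\sigma(u)+\Lin v+\Q(v,v)+O(\|v\|_{C^1}^3).
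\end{equation}
Here $\Q$ is a symmetric bilinear expression in $(v,Dv)$. Regarding $v$ as the vector $(0,v)\in\R^2\times\R^4$, the form $\Q(v,v)_{ij}$ equals $\sigma(\partial_iv,\partial_jv)$ plus terms with an undifferentiated factor of $v$. With $\tau_j=\sigma(v,\partial_j\hat u)$ we have
$$(\Lin v)_{ij}=\partial_i\tau_j+\partial_j\tau_i+v^c\Big(\partial_c\sigma_{ab}\,\partial_i\hat u^a\partial_j\hat u^b-\partial_i(\sigma_{cb}\partial_j\hat u^b)-\partial_j(\sigma_{cb}\partial_i\hat u^b)\Big).$$
Write $v=(\dot w,\nu)$. For a model tensor, $\tau_j=\dot w_j+\langle\nu,\partial_j\psi\rangle$. So for $\sigma$ near a model tensor the pointwise linear map $v\mapsto(\tau,\nu)$ has an inverse $\T$, and
\begin{equation}\label{lin}
\Lin\,\T(\tau,\nu)=2\Sym D\tau+\Gamma\tau-2\langle\nu,A\rangle .
\end{equation}
This identity defines the zeroth order coefficients $\Gamma$ and $A=(\chi,\chib)$. We also put $G(\nu,\nu)=\sigma(\T(0,\nu),\T(0,\nu))$. All of these coefficients are smooth functions of the 2-jets of $u$ and $\sigma$. For a model tensor, differentiating (\ref{modelG}) gives
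$$\Gamma=0,\qquad A=B+D^2\psi,\qquad G=\langle\cdot,\cdot\rangle,$$
so the two uses of $A$ agree.

\subsection{The sign of a corrugation}
Let $\xi\neq0$ be a covector and $e$ a unit vector in its kernel. We call $\xi$ \textit{good} if $A(e,e)\ne0$, and define
$$n_\xi=\big(\chi(e,e),-\chib(e,e)\big),\qquad M_\xi=G(n_\xi,n_\xi)\,\xi\otimes\xi .$$
Note that $\langle n_\xi,A(e,e)\rangle=0$. A corrugation with phase $\xi\cdot x$ will add a nonnegative multiple of $M_\xi$ to the metric. By (\ref{lin}), any tensor in the span of $\chi,\chib$ can be added linearly. The next lemma shows that at a point of type I these two operations produce every tensor.

\begin{lemma}\label{sign}
Suppose $G=\langle\cdot,\cdot\rangle$ and $\chi,\chib$ are linearly independent. Then there are good unit covectors $\xi_1,\xi_2$ such that $M_{\xi_1},M_{\xi_2}$ lie strictly on opposite sides of the plane spanned by $\chi,\chib$.
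\end{lemma}
\begin{proof}
Identify a symmetric form $E$ with $(E_{11},E_{12},E_{22})\in\R^3$, and put $\beta(E)=\det(E,\chi,\chib)$. The kernel of $\beta$ is the plane in question, and $\beta$ is unchanged by a rotation of the frame. Let $e=(\cos\theta,\sin\theta)$, $\xi=(-\sin\theta,\cos\theta)$, $a(\theta)=\chi(e,e)$ and $b(\theta)=\chib(e,e)$. Computing in the frame $(e,\xi)$ gives $\beta(\xi\otimes\xi)=\frac12(ab'-a'b)$. Since $\langle n_\xi,n_\xi\rangle=-ab$,
$$\beta(M_\xi)=-\frac12ab(ab'-a'b)=-\frac14(a^2+b^2)^2\,\frac{d}{d\theta}\frac{b^2}{a^2+b^2}.$$
The function $b^2/(a^2+b^2)$ is a bounded quotient of real analytic functions, so it extends analytically across the zeros of its denominator. It is periodic, and it is not constant because $a,b$ are linearly independent. Its derivative therefore takes both signs on open sets. Finally, $\beta(M_\xi)\ne0$ implies that $\xi$ is good.
\end{proof}

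\subsection{Approximate solutions}
We fix a model tensor $\sigma_\infty$, a smooth map $u_\infty:U\to\R^4$, and tensors $\sigma_n\to\sigma_\infty$ in $C^\infty_{\rm loc}(U\times\R^4)$. It is enough that $\sigma_n$ be defined on each compact set for large $n$. We abbreviate $\G_n=\G_{\sigma_n}$.

We write $h=O_\mu(b)$ if $|D^jh|\le C_jb\mu^j$ for all $j\geq0$. In the next proposition the constants may depend on the fixed data, on $R$ and $K$, and on the constants in the hypotheses. They do not depend on $n,\mu,\lambda,\epsilon$.

\begin{proposition}\label{stage}
Suppose $0\in U$ is of type I, II or III for $u_\infty$. For all sufficiently small $R>0$ there are $r>0$ and $n_0$ with the following property. Let $n\ge n_0$, $K\ge1$, $\lambda\ge\mu\ge2/R$ and $0<\epsilon\le\lambda^{-10}$. Suppose that on $B_{2R}$
$$\|u-u_\infty\|_{C^3}\le r,\qquad D^3u=O_\mu(1),\qquad E=O_\mu(\epsilon^2),\qquad\supp E\subset\overline{B}_R .$$
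Then there is $v\in C_c^\infty(B_{2R},\R^4)$ with $v=O_\lambda(\epsilon)$ and
\begin{equation}\label{residual}
|\G_n(u+v)-\G_n(u)-E|\le C\big(\epsilon(\mu/\lambda)^K+\epsilon^3\lambda\big)\quad\text{on }B_R.
\end{equation}
For type I, the support of $v$ lies within distance $1/\mu$ of $\supp E$.
\end{proposition}
\begin{proof}
We expand $\G_n$ at $u$. Taking $R$ and $r$ small and $n_0$ large, we can make $\Gamma,A,G$ as close as we wish on $B_{2R}$ to their values for $(\sigma_\infty,u_\infty)$ at the origin. These coefficients, $\T$, the coefficients of $\Q$, and their first derivatives are all $O_\mu(1)$. Put $\varrho=\mu/\lambda$. Steps 1 to 3 treat types I and II, and Step 4 treats type III.

\step{Step 1: Decomposing a tensor}
We claim that there are fixed unit covectors $\xi_j$, uniformly good on $B_{2R}$, such that every $S=O_\mu(b^2)$ can be written as
\begin{equation}\label{decomp}
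S=\sum_ja_j^2M_{\xi_j}+\Lin Y,\qquad a_j=O_\mu(b),\quad Y=O_\mu(b^2).
\end{equation}
For type I, we also claim that $a_j$ and $Y$ are supported within distance $1/(K\mu)$ of $\supp S$.

For type I, take $\xi_1,\xi_2$ from Lemma \ref{sign} at the origin, and form $\beta$ from the present coefficients $\chi,\chib$. We may assume that $m_1=\beta(M_{\xi_1})$ and $m_2=-\beta(M_{\xi_2})$ have a positive lower bound. Choose a cutoff $\zeta=O_\mu(1)$, equal to one on $\supp S$ and with the required support. For a large constant $C_0$ put
$$a_1=\zeta\sqrt{\frac{C_0b^2+\beta(S)}{m_1}},\qquad a_2=\zeta\sqrt{\frac{C_0b^2}{m_2}}.$$
Then $\beta(S-\sum a_j^2M_{\xi_j})=0$, so this difference equals $-2\langle\nu,A\rangle$ for a unique $\nu$. We take $Y=\T(0,\nu)$.

For type II, we have $A=h\otimes m$ at the origin, with $h\ne0$ and $\langle m,m\rangle\ne0$. Hence $\langle n_\xi,n_\xi\rangle=-h(e,e)^2\langle m,m\rangle$ there. At most two directions fail to be good, so we can choose good unit covectors $\xi_1,\xi_2,\xi_3$ at successive angles $\pi/3$. The functions $G(n_{\xi_j},n_{\xi_j})$ have a common sign $\varsigma$ and are bounded away from zero. The tensor $P=\Lin\T(x,0)=2I+\Gamma x$ is close to $2I=\frac43\sum\xi_j\otimes\xi_j$. So for large $C_0$, the coefficients of $S+\varsigma C_0b^2P$ in the basis $\{M_{\xi_j}\}$ are at least $b^2$. We take their square roots for $a_j$, and $Y=-\varsigma C_0b^2\,\T(x,0)$.

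\step{Step 2: Oscillating modes}
Let $k$ be a fixed covector, uniformly good on $B_{2R}$, and let $e$ be a unit vector in its kernel. For complex valued $y=(\tau,\nu)$, equation (\ref{lin}) gives
$$\Lin\big(e^{i\lambda k\cdot x}\,\T(\lambda^{-1}\tau,\nu)\big)=e^{i\lambda k\cdot x}(\mathcal{A}+\lambda^{-1}\mathcal{D})y,$$
where
$$\mathcal{A}y=i(k\otimes\tau+\tau\otimes k)-2\langle\nu,A\rangle,\qquad\mathcal{D}y=2\Sym D\tau+\Gamma\tau .$$
A symmetric form vanishing on $(e,e)$ is uniquely of the form $k\otimes\tau+\tau\otimes k$. Since $A(e,e)\neq0$, the map $\mathcal{A}$ has a pointwise right inverse $\mathcal{R}=O_\mu(1)$, and its kernel contains an element with $\nu=n_k$. Given $y_0=O_\mu(b)$, the sum $y=\sum_{l<K}(-\lambda^{-1}\mathcal{R}\mathcal{D})^ly_0$ satisfies
\begin{equation}\label{neumann}
y=y_0+O_\mu(b\varrho),\qquad(\mathcal{A}+\lambda^{-1}\mathcal{D})y=\mathcal{A}y_0+O_\mu(b\varrho^K),\qquad\supp y\subset\supp y_0 .
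\end{equation}

We use this in two ways. First, for $S=O_\mu(b)$ we take $y_0=\mathcal{R}S$. This gives a real $Z=O_\lambda(b)$, supported in $\supp S$, with
\begin{equation}\label{forced}
|\Lin Z-\re(e^{i\lambda k\cdot x}S)|\le Cb\varrho^K .
\end{equation}
Second, let $\xi=k/|k|$ and let $a=O_\mu(b)$ be real. We take $y_0\in\ker\mathcal{A}$ with $\nu=\sqrt2\,a\,n_\xi/(\lambda|k|)$. This gives a \textit{wave} $W$ of amplitude $a$, supported in $\supp a$, with $|\Lin W|\le Cb\varrho^K$ and
$$(W,DW)=\re(e^{i\lambda k\cdot x}J),\qquad J=\big(0,\ i\sqrt2\,a\,\xi\otimes\T(0,n_\xi)\big)+O_\mu(b\varrho).$$
Regarding $\Q$ as a bilinear form on 1-jets, we have $\Q(W,W)=\frac12\Q(J,\bar J)+\frac12\re(e^{2i\lambda k\cdot x}\Q(J,J))$. We call the first term the \textit{mean} of the wave. It equals
\begin{equation}\label{mean}
\tfrac12\Q(J,\bar J)=a^2M_\xi+O_\mu(b^2\varrho).
\end{equation}

\step{Step 3: Superposition}
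Fix $\Lambda\geq2$ so large that all covectors within distance $1/\Lambda$ of some $\xi_j$ are uniformly good. We number the waves in the order of their construction, and give the $\alpha$-th wave the covector $k_\alpha=\Lambda^\alpha\xi_j$, where $\xi_j$ is its direction. Then $2k_\alpha$, and $k_\alpha\pm k_{\alpha'}$ for $\alpha\neq\alpha'$, are uniformly good.

Start from $S_0=E$. Given $S_l=O_\mu(\epsilon^2\varrho^l)$, decompose it by (\ref{decomp}) with a term $\Lin Y_l$, and construct one wave for each amplitude $a_j$. By (\ref{mean}), the sum of $\Lin Y_l$ and the means of these waves is $S_l-S_{l+1}$, with $S_{l+1}=O_\mu(\epsilon^2\varrho^{l+1})$. After $K$ rounds, let $W$ be the sum of all the waves and $Y=\sum Y_l$. Then
$$\Lin Y+\Q(W,W)=E-S_K+\sum_k\re(e^{i\lambda k\cdot x}S^{(k)}),\qquad S^{(k)}=O_\mu(\epsilon^2),$$
where $k$ runs over the good covectors just listed. By (\ref{forced}) there is $Z=O_\lambda(\epsilon^2)$ such that $\Lin Z$ cancels the last sum up to $C\epsilon^2\varrho^K$.

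Put $v=W+Y+Z$. We have $\|W\|_{C^1}\le C\epsilon$ and $\|Y+Z\|_{C^1}\le C\epsilon^2\lambda$, so (\ref{taylor}) gives (\ref{residual}). For type I the support grows by at most $1/(K\mu)$ in each round. For type II we multiply $v$ by a fixed cutoff which equals one on $B_R$.

\step{Step 4: Points of type III}
By symmetry we may assume that $\chi$ is nondegenerate. With $\nu=(0,-\varphi)$, the equation $\Lin\T(\tau,\nu)=E$ becomes
$$2\Sym D\tau+\Gamma\tau+\varphi\chi=E,$$
which is the linearized embedding equation of \cite{LW,Ro}. After a linear change of coordinates, $\chi$ is close to $\pm{\rm diag}(1,c)$ with $c=\pm1$. We use the $11$ component to eliminate $\varphi$. What remains is
$$\partial_2\tau=\mathsf{M}\,\partial_1\tau+\mathsf{B}\tau+\mathsf{f},\qquad
\mathsf{M}=\begin{pmatrix}2\chi_{12}/\chi_{11}&-1\\ \chi_{22}/\chi_{11}&0\end{pmatrix}.$$
Here $\mathsf{M}$ is close to $\mathsf{M}_0=\left(\begin{smallmatrix}0&-1\\c&0\end{smallmatrix}\right)$ and $\mathsf{B}$ is small. Moreover $\mathsf{M},D\mathsf{M},\mathsf{B}=O_\mu(1)$ and $\mathsf{f}=O_\mu(\epsilon^2)$. We claim that there is a solution $\tau=O_\mu(\epsilon^2\mu)$ on $B_{3R/2}$.

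If $c=1$, then $\partial_2-\mathsf{M}_0\partial_1$ is a multiple of the Cauchy-Riemann operator on $\tau_1+i\tau_2$. The Cauchy transform provides a right inverse $L^2(B_{2R})\to H^1(B_{2R})$, bounded uniformly for $R\le1$. A Neumann series gives a solution with $\|\tau\|_{H^1}\le C\epsilon^2$. After rescaling a disc of radius $R/(4\mu)$ to unit size, the coefficients are bounded in every $C^j$. Interior elliptic estimates then prove the claim.

If $c=-1$, we use a fixed cutoff, equal to one on $B_{3R/2}$, to extend the coefficients by $(\mathsf{M}_0,0)$ outside $B_{2R}$. The system is strictly hyperbolic, with a symmetrizer bounded in $C^1$. We solve it in a horizontal strip containing $B_{2R}$, with zero data on the lower edge. The derivative $\partial_1^j\tau$ solves a system with the same principal part and a bounded zeroth order coefficient, whose source is at most $|\partial_1^j\mathsf{f}|+C\sum_{i<j}\mu^{j-i}|\partial_1^i\tau|$. The energy inequality and induction give $\|\partial_1^j\tau(\cdot,x_2)\|_{L^2}\le C_j\epsilon^2\mu^j$. The claim follows from the Sobolev inequality, using the equation for the $x_2$ derivatives.

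In both cases $v=\T(\tau,\nu)=O_\mu(\epsilon^2\mu^2)$. We multiply $v$ by a fixed cutoff supported in $B_{3R/2}$ and equal to one on $B_R$. By (\ref{taylor}), the left side of (\ref{residual}) is at most $C\epsilon^4\mu^6\le C\epsilon^3$.
\end{proof}

\section{Openness}
We keep the data $\sigma_n\to\sigma_\infty$ and $u_\infty$ of Section 2.3, and suppose also that $u_n\to u_\infty$ in $C^\infty_{\rm loc}(U)$. Convergence in $C_c^\infty(U)$ means smooth convergence with supports in a fixed compact subset of $U$.

\begin{theorem}\label{open}
Suppose $u_\infty$ is regular, and let $E_n\to0$ in $C^\infty_c(U)$ be symmetric 2-tensors. Then there are $v_n\to0$ in $C_c^\infty(U,\R^4)$ such that, for all large $n$,
\begin{equation}\label{exact}
\G_n(u_n+v_n)=\G_n(u_n)+E_n .
\end{equation}
\end{theorem}

We first solve the equation near a single point.

\begin{lemma}\label{local}
Suppose $0$ is of type I, II or III for $u_\infty$, and $R>0$ is sufficiently small. For any $E_n\to0$ in $C_c^\infty(U)$ there are $v_n\to0$ in $C_c^\infty(U,\R^4)$, supported in $\overline B_{2R}$, such that (\ref{exact}) holds on $B_{R/4}$ for large $n$. If the type is I and $\supp E_n\subset B_{R/8}$, then (\ref{exact}) holds on all of $U$.
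\end{lemma}
\begin{proof}
Take $R,r$ from Proposition \ref{stage}, with $\overline B_{3R}\subset U$. Norms are over $B_{3R}$ unless indicated. For a map $u$ we denote the error by $E[u]=\G_n(u_n)+E_n-\G_n(u)$. All constants below are independent of $n$.

\step{Step 1: One iteration}
Let $m\ge12$ be an integer and put $J=30m$. Suppose that $\|u-u_\infty\|_{C^4}\le r/2$ and, for some $\rho\in[R/4,R/2]$ and a large number $\theta$,
\begin{equation}\label{level}
\|E[u]\|_{C^0(B_\rho)}\le\theta^{-2m},\qquad\|u\|_{C^{J+1}}\le\theta^J .
\end{equation}
Put $\mu=\theta^{11/10}$, $\lambda=\theta^{6/5}$, $\theta'=\theta^{5/4}$, $\epsilon=\theta^{-m}$ and $K=20m$. Choose a kernel in $C_c^\infty(B_1)$ with integral one and vanishing moments of orders $1,\dots,J$. Let $S_\mu$ be convolution with this kernel at scale $1/\mu$, and put
$$\tilde u=S_\mu u,\qquad\tilde E=S_\mu(\mathbf{1}_{B_\rho}E[u]).$$
On $B_{2R}$ we have $\|\tilde u-u\|_{C^3}\le C_m/\mu$. So for large $\theta$, Proposition \ref{stage} applies to $(\tilde u,\tilde E)$ with constants depending only on $m$. It gives $v$ with
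\begin{equation}\label{vbound}
\|v\|_{C^j}\le C_{j,m}\,\theta^{-m+6j/5}\quad\text{for all }j.
\end{equation}

The chain rule and interpolation give $\|E[u]\|_{C^J}\le C_m(1+\|u\|_{C^{J+1}})$. Therefore, on $B_{\rho'}$ with $\rho'=\rho-1/\mu$,
$$|\tilde E-E[u]|+|\tilde u-u|+|D\tilde u-Du|\le C_m(\theta/\mu)^J=C_m\theta^{-3m}.$$
Together with (\ref{residual}) this gives $|E[u+v]|\le C_m\theta^{-3m+6/5}$ on $B_{\rho'}$. Since $m\geq12$, there is a threshold $\Theta_m$ such that for $\theta\ge\Theta_m$,
\begin{equation}\label{next}
\|E[u+v]\|_{C^0(B_{\rho'})}\le(\theta')^{-2(m+1)},\qquad\|u+v\|_{C^{J+1}}\le(\theta')^J,\qquad\|v\|_{C^{\lfloor m/2\rfloor}}\le\theta^{-1}.
\end{equation}

\step{Step 2: Smooth convergence}
Fix a starting level $m_0\geq12$, and put $\theta_k=\theta_0^{(5/4)^k}$. Choose $\theta_0\ge\Theta_{m_0}$ so large that
$$\sum_k\theta_k^{-1}\le\min\Big(\frac r4,\frac R{32},\frac1{m_0}\Big),\qquad\sup_n\|u_n\|_{C^{30m_0+1}}\le\theta_0^{30m_0}.$$
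For all large $n$ we have $\|u_n-u_\infty\|_{C^4}\le r/4$, and $u^{(0)}=u_n$ satisfies (\ref{level}) with $\theta=\theta_0$ and $\rho=R/2$. By (\ref{next}) we can repeat Step 1 indefinitely. The radii stay above $R/4$, and the iterates $u^{(k)}$ stay within $r/2$ of $u_\infty$ in $C^4$.

We raise the level along the way. While we iterate at level $m$, estimate (\ref{vbound}) gives $\|u^{(k)}\|_{C^{J'+1}}=o(\theta_k^{J'})$ as $k\to\infty$, where $J'=30(m+1)$. The first inequality of (\ref{next}) is already the one required at level $m+1$. So after finitely many iterations $\theta_k\ge\Theta_{m+1}$ and (\ref{level}) holds at level $m+1$, and we continue at that level.

The levels tend to infinity, so $u^{(k)}$ converges in every $C^j$ by (\ref{next}). The limit $u_n+v_n$ solves (\ref{exact}) on $B_{R/4}$, and $\|v_n\|_{C^{\lfloor m_0/2\rfloor}}\le1/m_0$. Letting $m_0$ tend to infinity slowly with $n$, we obtain $v_n\to0$ smoothly.

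For type I, the correction and the new error in each iteration are supported within distance $2/\mu$ of the support of the old error. These distances add up to at most $R/16$. So if $\supp E_n\subset B_{R/8}$, then $\supp v_n\subset B_{R/4}$, and (\ref{exact}) holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Let $\mathcal K$ be a compact set containing all the supports. Suppose first that every point of $\mathcal K$ is of type I. Cover $\mathcal K$ by finitely many of the discs of radius $R/8$ given by Lemma \ref{local}, and split $E_n$ by a subordinate partition of unity. We realize the pieces one after another. This is possible because after each correction the maps still converge to $u_\infty$.

In general, $\mathcal K$ contains finitely many points of types II and III. We apply Lemma \ref{local} on disjoint closed discs about them, which contain no other such points. The remaining error tends to zero, and is supported in a fixed compact set of points of type I. The first case now applies.
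\end{proof}

\section{The Model Problem: Existence}
In this section we construct regular solutions of $\G_\sigma(u)=0$ for model tensors $\sigma$. As in \cite{Ro}, for symmetric forms we write
$$\mathcal{P}(a,b)=\tr a\tr b-\tr(ab)=a_{11}b_{22}+a_{22}b_{11}-2a_{12}b_{12}.$$
We also put $\cc S=\partial_2^2S_{11}+\partial_1^2S_{22}-2\partial_1\partial_2S_{12}$. On $\R^2$, the equation $2\Sym Dw=-S$ is solvable exactly when $\cc S=0$. Direct differentiation gives
\begin{equation}\label{gauss}
\cc\big(dp\,dq-2\langle B,\psi\rangle-H\big)=\mathcal{P}(B^1,B^2)-\mathcal{P}(\chi,\chib),\qquad B=(B^1,B^2).
\end{equation}
In all our examples $\mathcal{P}(B^1,B^2)=0$, so the problem reduces to the Gauss equation $\mathcal{P}(\chi,\chib)=0$.

\subsection{The caps}
The pair $p=\frac12|x|^2$, $q$ harmonic, solves the Gauss equation with $B=0$. It describes a flat section of the Minkowski light cone to leading order. We identify $\R^2$ with $\mathbb{C}$.

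\begin{proposition}\label{caps}
Let $B=0$ and $H=0$. For every integer $j\ne0$ there is a regular solution of $\G_\sigma(u)=0$ on $\R^2$ such that, for $|x|\ge1$,
\begin{equation}\label{tail}
\chi=|dx|^2,\qquad\chib=-2j(2j-1)\re(x^{2j-2}dx^2).
\end{equation}
\end{proposition}
\begin{proof}
For $j>0$ take $p=\frac12|x|^2$ and $q=-\re x^{2j}$. Every point is of type I, except that the origin is of type III when $j\geq2$.

For $j<0$ we must remove the pole of $q$. Put $k=-2j\ge2$, and use polar coordinates $(r,\theta)$. Choose a smooth function $\varsigma(r)$ equal to $k$ for $r\le\frac12$ and to $-k$ for $r\ge1$, which is real analytic with $\varsigma'<0$ on $(\frac12,1)$. Define positive functions $h,m$ on $(0,\infty)$ by
$$\frac{rh'}{h}=\varsigma,\qquad\frac{rm'}{m}=\frac{r\varsigma'+\varsigma^2-\varsigma}{k^2-\varsigma},\qquad h(1)=m(1)=1 .$$
The denominator is positive since $k\geq2$. Let $p=p(r)$ satisfy $p'=m$, and let $q=-h(r)\cos k\theta$. Near the origin $m$ and $h$ are positive multiples of $r$ and $r^k$, so $p,q$ are smooth. For $r\ge1$ we have $m=r$ and $h=r^{-k}$, which gives (\ref{tail}).

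Put $\omega=(k^2-\varsigma)h/r^2>0$. In the orthonormal polar frame,
$$\chi=\begin{pmatrix}m'&0\\0&m/r\end{pmatrix},\qquad
\chib=\begin{pmatrix}-h''\cos k\theta&k(h/r)'\sin k\theta\\k(h/r)'\sin k\theta&\omega\cos k\theta\end{pmatrix}.$$
Since $r^2h''/h=r\varsigma'+\varsigma^2-\varsigma$, the equation for $m$ says that $m'\omega=mh''/r$. This is $\mathcal{P}(\chi,\chib)=0$, so $w$ exists by (\ref{gauss}).

It remains to check regularity. At the origin $\chi$ is definite and $\chib$ is traceless, so the type is I or III. For $r>0$ the two forms are dependent exactly when
$$h''\cos k\theta=0\quad\text{and}\quad(h/r)'\sin k\theta=0.$$
The function $h''$ has finitely many zeros, because it is analytic on $(\frac12,1)$ and positive outside a compact subset of this interval. The function $(h/r)'$ vanishes only where $\varsigma=1$, and there $h''<0$. So there are finitely many dependent points, of two kinds. If $(h/r)'=0=\cos k\theta$, then $\chib=0$ and $m'\ne0$, and the type is III. If $h''=0=\sin k\theta$, then both forms are nonzero, and the type is II.
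\end{proof}

\subsection{A periodic family}
In the coordinate $x^j$, the two forms in (\ref{tail}) are positive multiples of the components of
$$B_\star=\big(dx_1^2+dx_2^2,\ dx_2^2-dx_1^2\big).$$
We now join the constant second fundamental form $B_\star$ to a periodic one of mean zero. For $\vartheta\in[0,\frac\pi2]$, let $\sigma^\vartheta$ be the model tensor with
$$B=\cos\vartheta\,B_\star,\qquad H=\sin^2\vartheta\,H_\star,\qquad H_\star=\tfrac12(dx_2^2-dx_1^2),$$
and put $T(t)=\cos\vartheta+\sin\vartheta\cos t$. We need a solution of Mathieu's equation.

\begin{lemma}\label{mathieu}
There are $\alpha>0$ and $X\in C^\infty(\R)$, depending smoothly on $\vartheta\in[0,\frac\pi2]$, such that
$$X''=-\alpha TX,\qquad X(t+2\pi)=-X(t),\qquad|X|\le1,$$
and $X'$ vanishes only on $2\pi\mathbb{Z}$. In particular $X'$ and $T$ have no common zero.
\end{lemma}
\begin{proof}
Give $H^1_0(-\pi,\pi)$ the norm $(\int X'^2)^{1/2}$. The form $\int TX^2$ defines a compact self-adjoint operator, whose largest eigenvalue $1/\alpha$ is positive since $T(0)>0$. Its eigenfunctions solve the stated equation with Dirichlet conditions, so this eigenvalue is simple. Since $|X|$ is a maximizer whenever $X$ is, we may take $X>0$ on $(-\pi,\pi)$. Then $X$ is even, and we normalize it by $X(0)=1$. Simplicity gives smooth dependence on $\vartheta$.

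Extend $X$ as a solution on $\R$. Since $T$ is even about $\pi$, the function $X$ is odd about $\pi$, and so $X(t+2\pi)=-X(t)$. On $[0,\pi]$ the function $T$ is nonincreasing, with $T(0)>0$. Hence $X'$ first decreases strictly from $X'(0)=0$, and after that it can only increase to $X'(\pi)<0$. Thus $X'<0$ on $(0,\pi]$, and the remaining claims follow.
\end{proof}

\begin{proposition}\label{periodic}
There is a smooth family of maps $u^{\vartheta,\eta}:\R^2/4\pi\mathbb{Z}^2\to\R^4$, for $(\vartheta,\eta)\in[0,\frac\pi2]\times[0,1]$, such that
$$\G_{\sigma^\vartheta}(u^{\vartheta,\eta})=0,\qquad u^{0,0}=0,$$
and $u^{\vartheta,\eta}$ is regular whenever $\vartheta=0$ or $\eta=1$.
\end{proposition}
\begin{proof}
Write $X_i=X(x_i)$ and $T_i=T(x_i)$, and put
$$p=-\sin\vartheta\,(\cos x_1+\cos x_2)+\frac{\eta}{2\alpha}X_1X_2,\qquad q=\sin\vartheta\,(\cos x_1-\cos x_2).$$
With $c=1-\frac\eta2X_1X_2>0$ and $b=\frac{\eta}{2\alpha}X_1'X_2'$, we find
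$$\chi=\begin{pmatrix}cT_1&b\\b&cT_2\end{pmatrix},\qquad\chib=\begin{pmatrix}-T_1&0\\0&T_2\end{pmatrix},\qquad\mathcal{P}(\chi,\chib)=0.$$
The functions $X$ and $X'$ have mean zero. So $\psi$ has mean zero, and $dp\,dq$ has mean $\sin^2\vartheta\,H_\star$. The periodic tensor $S=dp\,dq-2\langle B,\psi\rangle-H$ therefore has mean zero, and $\cc S=0$ by (\ref{gauss}). The latter says that the Fourier coefficient of $S$ at $k\neq0$ vanishes on $(k^\perp,k^\perp)$, so it is uniquely of the form $k\otimes y+y\otimes k$. Hence $2\Sym Dw=-S$ has a unique periodic solution of mean zero. It depends smoothly on the parameters, and vanishes when $\vartheta=\eta=0$.

Points with $T_1T_2\ne0$ are of type I. This settles the case $\vartheta=0$, where $T=1$. Let $\eta=1$. If $T_1=T_2=0$, then $\chib=0$ and $b\neq0$ by Lemma \ref{mathieu}, so the type is III. If $T_1=0\ne T_2$, then the type is I unless $X_2'=0$, in which case it is II. The case $T_2=0\neq T_1$ is symmetric. The zeros of $T$ and $X'$ are isolated, so $u^{\vartheta,1}$ is regular.
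\end{proof}

The term $X_1X_2$ displaces the surface in a null direction, which is why it enters the Gauss equation linearly. Without it, $A$ would vanish wherever $T_1=T_2=0$.

\section{Spacetime: Existence}
\subsection{Additional Setup}
We may assume that $\Sigma$ is connected, since uniformly small changes keep the images of disjoint components disjoint. Let $f:\Sigma\to\M$ be a smooth spacelike immersion. Fix a future timelike vector field on $\M$, and let $e_0$ be its normalized projection to the normal bundle of $f$. Let $e_3$ be the unit normal orthogonal to $e_0$ which is determined by the orientations. The \textit{standard frame} of $f$ is
$$L=\tfrac12(e_3+e_0),\qquad\Lb=\tfrac12(e_3-e_0).$$
A \textit{null frame} is any boost $(b^{-1}L,b\Lb)$ of the standard frame by a positive function $b$. We use the standard frame unless we say otherwise. A null frame identifies each normal plane with $(\R^2,\langle\cdot,\cdot\rangle)$, and the vector valued second fundamental form of $f$ with a pair $A_f$ of symmetric forms.

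For $z\in\Sigma$ and small $\psi=(p,q)$ put $\mathcal{E}_f(z,\psi)=\exp_{f(z)}(pL+q\Lb)$. By the first variation of the induced metric,
\begin{equation}\label{fermi}
\mathcal{E}_f^\star g=f^\star g-2\langle A_f,\psi\rangle+dp\,dq+O(|\psi|^2)\,dz\,dz+O(|\psi|)\,dz\,d\psi+O(|\psi|)\,d\psi\,d\psi .
\end{equation}

\begin{definition}
A displacement of $f$ of size at most $\epsilon$ is a map $z\mapsto\mathcal{E}_f(\phi(z),\psi(z))$, where $\phi:\Sigma\to\Sigma$ and $\psi:\Sigma\to\R^2$ are smooth, $\phi$ is within $C^1$ distance $\epsilon$ of the identity, and $|d\psi|_\gamma\le\epsilon$. Its height is $\sup(|\psi|+{\rm dist}_\gamma(\phi,{\rm id}))$.
\end{definition}

In each construction below, the height can be made arbitrarily small once $f$, the frame and the bound on the size are fixed. We always take it small enough for the following two facts to hold.
\begin{itemize}
\item[(D1)] Suppose $\Lambda^{-1}\gamma\le f^\star g\le\Lambda\gamma$, and the size is less than a constant depending only on $\Lambda$ and $\gamma$. Then the displacement is joined to $f$ through spacelike immersions, and these are embeddings if $f$ is.
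\item[(D2)] Suppose the 1-jets of $f$ and the frame lie in fixed compact sets. Then a displacement of size at most $\epsilon$ is within $C^1$ distance $C\epsilon$ of $f$, where $C$ depends only on these sets.
\end{itemize}
For (D1), let $\phi_t$ be the geodesic homotopy from the identity to $\phi$, which consists of diffeomorphisms. The maps $\mathcal{E}_f(\phi_t,t\psi)$ are spacelike by (\ref{fermi}). If $f$ is an embedding, then so is $\mathcal{E}_f$ near $\Sigma\times\{0\}$, and hence so are these maps. Fact (D2) follows from the chain rule, since $d\mathcal{E}_f=(df,L,\Lb)$ along $\Sigma\times\{0\}$.

We now show how the model tensors arise. Let $z$ be a local conformal coordinate, $\gamma=\Omega^2|dz|^2$, and fix a point $z_0$. For $N\geq1$ and $s>0$, put $\delta=s/(N\Omega(z_0))$ and
\begin{gather*}
\pi_0(x)=z_0+\frac xN,\qquad\pi(x,w,\psi)=\mathcal{E}_f\Big(z_0+\frac{x+\delta^2w}{N},\ \frac{s}{N^2}\psi\Big),\\
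\sigma=\frac{N^4}{s^2}\big(\pi^\star g-\pi_0^\star\gamma\big).
\end{gather*}
The equation $\G_\sigma(u)=0$ says exactly that $\pi\circ\hat u\circ\pi_0^{-1}$ is isometric.

\begin{lemma}\label{blowup}
Let $H_f=\gamma-f^\star g$, and take the components of $H_f$ and $A_f$ in the coordinate $z$. Put $y=x+\delta^2w$. If $\delta\le1$, then
$$\sigma=2\,dx\cdot dw+dp\,dq+\delta^2|dw|^2-\Big(\frac{2}{s}\big\langle(A_f)_{ij},\psi\big\rangle+\frac{N^2}{s^2}(H_f)_{ij}\Big)dy^idy^j+O(N^{-1}),$$
with $A_f,H_f$ evaluated at $\pi_0(y)$. The remainder estimate holds in every $C^k$ on compact sets. Its constants may depend on $f$ and the frame, but are uniform in $s$ and locally uniform in $z_0$.
\end{lemma}
\begin{proof}
Substitute $f^\star g=\gamma-H_f$ in (\ref{fermi}). With $\omega=(\Omega\circ\pi_0)^2/\Omega(z_0)^2=1+O(N^{-1})$, the terms involving $\gamma$ contribute
$$\frac{\omega(y)|dy|^2-\omega(x)|dx|^2}{\delta^2}=\Big(\int_0^1D\omega(x+t\delta^2w)\cdot w\,dt\Big)|dx|^2+\omega(y)\big(2\,dx\cdot dw+\delta^2|dw|^2\big).$$
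The integral is $O(N^{-1})$. The three remainders in (\ref{fermi}) contribute $O(N^{-2})$, $O(N^{-1})$ and $O(sN^{-2})$, and $sN^{-2}=\delta\,\Omega(z_0)/N$. The other terms scale as displayed.
\end{proof}

\subsection{The Background}
We begin with a Nash-Kuiper step. The amplitudes in the two null directions can be chosen independently, so no sign condition is needed.

\begin{lemma}\label{nash}
For each $\Lambda\geq1$ there is $C=C(\Lambda,\gamma)$ with the following property. Suppose $\Lambda^{-1}\gamma\le f^\star g\le\Lambda\gamma$. Let $S$ be a smooth symmetric 2-tensor with $|S|_\gamma\le\epsilon\le1$, supported in an open set $V$. Then $f$ has a displacement $f'$ of size at most $C\sqrt\epsilon$ and arbitrarily small height, equal to $f$ outside a compact subset of $V$, such that
$$|f'^\star g-f^\star g-S|_\gamma\le C\epsilon^2 .$$
\end{lemma}
\begin{proof}
Fix a finite atlas and a partition of unity. Using the phases $x_1,x_2,x_1+x_2$ in each chart, write $S=\sum_jc_j\,d\varphi_j^2$ with $|c_j|\le C\epsilon$ and $\supp c_j\subset\supp S$. Let $\nabla$ be the connection of $f^\star g$. We construct a 1-form $\tau$ and functions $p,q$, starting from zero and treating one term $c\,d\varphi^2$ at a time. Choose a cutoff $0\le\zeta\le1$, supported in the chart and in $V$, and equal to one on $\supp c$. Add the increments
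$$\dot p=\frac{\sqrt{2\epsilon}}{\lambda}\,\zeta\sin\lambda\varphi,\qquad\dot q=\frac{\sqrt2\,c}{\lambda\sqrt\epsilon}\sin\lambda\varphi,\qquad\dot\tau=-\frac12(\dot p\,dq+\dot q\,dp)-\frac{c}{4\lambda}\sin(2\lambda\varphi)\,d\varphi .$$
They change $2\Sym\nabla\tau+dp\,dq$ by $c\,d\varphi^2+O(\lambda^{-1})$. Choose each $\lambda$ large in turn. At the end
$$|dp|+|dq|\le C\sqrt\epsilon,\qquad|\nabla\tau|\le C\epsilon,$$
while $\tau,p,q$ and $2\Sym\nabla\tau+dp\,dq-S$ are as small as we wish in $C^0$.

Put $\phi=\exp(\tau^\#)$, using the metric $f^\star g$, and $f'=\mathcal{E}_f(\phi,p,q)$. By (\ref{fermi}),
$$f'^\star g=f^\star g+2\Sym\nabla\tau+dp\,dq+O(|\nabla\tau|^2)+o(1),$$
where the last term tends to zero with the height.
\end{proof}

Give $\Sigma$ the complex structure of $\gamma$, and fix a nonconstant meromorphic function $\Phi$. Let $\mathcal{S}$ be the finite set of its poles and critical points. On $\Sigma\setminus\mathcal{S}$ the function $\Phi$ is a local conformal coordinate, with $\gamma=\Omega_\Phi^2|d\Phi|^2$. It transfers the constant forms of Section 4.2 to $\Sigma\setminus\mathcal S$:
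$$B_\star=\big(|d\Phi|^2,-\re(d\Phi^2)\big),\qquad H_\star=-\tfrac12\re(d\Phi^2).$$
We now insert a cap at each point of $\mathcal{S}$. Elsewhere we leave the metric defect that the periodic family will fill.

\begin{proposition}\label{background}
Let $f_n$ be smooth spacelike immersions with $f_n^\star g\to\gamma$ uniformly. Then there are $\epsilon_n\to0$ such that, for large $n$, finitely many displacements of total size at most $\epsilon_n$ turn $f_n$ into an immersion $f$ with the following data. There are a null frame of $f$, a compact set $\Sigma_n\subset\Sigma\setminus\mathcal{S}$, a smooth function $\kappa>0$, and the square $a$ of a smooth function supported in the interior of $\Sigma_n$, such that:
\begin{enumerate}
\item $|\gamma-f^\star g-a^2H_\star|\le\epsilon_na^2$ on $\Sigma\setminus\mathcal{S}$,
\item $|A_f-\kappa B_\star|<\epsilon_n\kappa$ on $\Sigma_n\cap\{a=0\}$,
\item $a\le\epsilon_n\Omega_\Phi$ on $\Sigma\setminus\mathcal{S}$.
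\end{enumerate}
The norms are those of $|d\Phi|^2$.
\end{proposition}
\begin{proof}
\step{Step 1: Inserting the caps}
About each point of $\mathcal{S}$ fix a holomorphic coordinate $z$ in which $\Phi={\rm const}+z^j$, with $j\ne0$. Put $e_n=\sup|f_n^\star g-\gamma|_\gamma$ and $\delta_n=e_n^{1/3}+1/n$. Apply Lemma \ref{blowup} to $f_n$ at $z_0=0$, with $s=\delta_nN\Omega(0)$. We have $e_n/\delta_n^2\to0$, and $s\to\infty$ as $N\to\infty$ for fixed $n$. So if $N=N_n$ is large enough, the resulting tensors $\sigma_n$ converge to the model tensor with $B=0$ and $H=0$. We write $x=Nz$, and may assume that the discs $\{|x|\le6\}$ are disjoint.

Let $\Sigma_n$ be the complement of the discs $\{|x|<1\}$. Take a smooth $\zeta\geq0$ on $\Sigma$ which vanishes exactly on the discs $\{|x|\le2\}$ and equals one outside the discs $\{|x|\le3\}$. Put
$$a=a_n\zeta^2,\qquad\gamma_n=\gamma-a^2H_\star.$$
Choose the constant $a_n>0$ so small that $a\le\Omega_\Phi/n$, and that $\sigma_n$ has the same limit when $\gamma$ is replaced by $\gamma_n$ in its definition. We make this replacement.

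Let $u_\infty$ be the solution of Proposition \ref{caps} for the exponent $j$. Then $\G_{\sigma_n}(u_\infty)\to0$. Apply Theorem \ref{open} on $B_5$, with $u_n=u_\infty$ and $E_n$ equal to $-\G_{\sigma_n}(u_\infty)$ times a cutoff. We obtain $v_n\to0$ with $\G_{\sigma_n}(u_\infty+v_n)=0$ on $B_4$. Multiply $u_\infty+v_n$ by a fixed cutoff supported in $B_6$ and equal to one on $B_5$, and compose its graph with $\pi$. Doing this at every point of $\mathcal S$ gives a displacement $f'$ of $f_n$ of size $O(\delta_n)$. It satisfies $f'^\star g=\gamma_n$ on the discs $\{|x|\le4\}$, and $\sup|f'^\star g-\gamma_n|_\gamma\to0$ as $n\to\infty$.

\step{Step 2: The second fundamental form}
On $\{|x|\le3\}$ we compute in the coordinates $(z,\psi)$ given by $\mathcal{E}_{f_n}$. Along $f'$ the ambient metric is $\Omega(0)^2|dz|^2+dp\,dq+o(1)$, and for $N_n$ large its Christoffel symbols are $o(s)$. The first derivatives of $f'$ are $(I,0)+o(1)$. Its second derivatives are
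$$\big(N\delta_n^2D^2w,\ sD^2\psi\big)=s\big((0,D^2\psi_\infty)+o(1)\big),$$
where $(w,\psi)=u_\infty+v_n$, $u_\infty=(w_\infty,\psi_\infty)$, and $D$ denotes differentiation in $x$. So $f'$ has a null frame $(\partial_p,\partial_q)+o(1)$, in which the $z$-components of its second fundamental form are $s(D^2\psi_\infty+o(1))$. By (\ref{tail}), on the annulus $\{1\le|x|\le2\}$ the leading term is the tensor
$$\frac{s}{|\Phi'(z)|^2}\big(|d\Phi|^2,-b^2\re(d\Phi^2)\big),\qquad b^2=2j(2j-1)|x|^{2j-2},\quad b>0 .$$
Replacing the frame $(L,\Lb)$ by $(b^{-1}L,b\Lb)$ turns this into $\kappa B_\star$, with $\kappa=sb/|\Phi'|^2$. These annuli make up $\Sigma_n\cap\{a=0\}$, so the second property holds for $f'$.

\step{Step 3: Reducing the error}
The error $\gamma_n-f'^\star g$ is supported in the complement $V$ of the discs $\{|x|\le3\}$. Apply Lemma \ref{nash} repeatedly, with $S$ the current error and this fixed set $V$. For large $n$ each application at least halves the error, so the sum of the sizes tends to zero as $n\to\infty$. After finitely many applications the error is at most $a_n^2/n$ in the norm of $|d\Phi|^2$. It vanishes outside $V$, and $a=a_n$ on $V$, so the first property holds. The map is unchanged on the discs, so the second property persists. Finally, we extend $\kappa$, and the boost relating our frame to the standard one, from the annuli to positive functions on $\Sigma$.
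\end{proof}

\subsection{The Embedding}
\begin{theorem}\label{main}
Let $f_n:\Sigma\to\M$ be smooth spacelike immersions with $f_n^\star g\to\gamma$ uniformly. For all large $n$, finitely many displacements turn $f_n$ into a smooth isometric immersion. Their total size tends to zero as $n\to\infty$, and their heights can be taken arbitrarily small.
\end{theorem}
\begin{proof}
Let $f,\Sigma_n,\kappa,a$ and the frame be given by Proposition \ref{background}. They depend on $n$, as do the constants $C_n$ below. We construct one further displacement, working in the coordinate $z=\Phi$.

\step{Step 1: The approximate solution}
Choose a smooth $\eta:\Sigma\to[0,1]$, supported in $\Sigma_n$ and equal to one on $\supp a$. For large $N$, define functions $s$, $\delta$ and $\vartheta\in[0,\frac\pi2)$ by
$$s\cos\vartheta=\kappa,\qquad s\sin\vartheta=Na,\qquad\delta=\frac{s}{N\Omega_\Phi}.$$
Near $\Sigma_n$ we have $\delta\le\epsilon_n+C_n/N$. For a bounded map $u=(w,\psi):\Sigma\to\R^4$ supported near $\Sigma_n$, put
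$$F[u](z)=\mathcal{E}_f\Big(z+\frac{\delta(z)^2}{N}w(z),\ \frac{s(z)}{N^2}\psi(z)\Big),$$
and $F[u]=f$ off the support of $u$. The addition is performed in a local inverse of $\Phi$, so $F[u]$ is well defined for large $N$. Our approximate solution is
$$u_n(z)=u^{\vartheta(z),\eta(z)}\big(N\Phi(z)\big).$$
Outside $\Sigma_n$ we have $a=\vartheta=\eta=0$. So $u_n=0$ and $F[u_n]^\star g=\gamma$ there.

\step{Step 2: The limits at small scale}
Given $z_0\in\Sigma_n$, use the coordinate $x=N(z-z_0)$, and write $s_0=s(z_0)$, $\delta_0=\delta(z_0)$. Then
\begin{equation}\label{chart}
\frac{N^4}{s_0^2}\,\pi_0^\star\big(F[u]^\star g-\gamma\big)=\G_{\sigma_{n,z_0}}(u\circ\pi_0),
\end{equation}
where $\sigma_{n,z_0}$ is the tensor of Lemma \ref{blowup} for the constant $s_0$, pulled back by the map
$$(x,w,\psi)\mapsto\Big(x,\ \frac{\delta^2}{\delta_0^2}\,w,\ \frac{s}{s_0}\,\psi\Big),$$
with $\delta,s$ evaluated at $\pi_0(x)$. We claim that the following holds if $N=N_n$ is large enough.
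\begin{itemize}
\item[$(\ast)$] Along any sequence $n\to\infty$ with points $z_n\in\Sigma_n$, a subsequence satisfies $\sigma_{n,z_n}\to\sigma^{\vartheta}$ and $u_n\circ\pi_0\to u^{\vartheta,\eta}(\cdot+x_\star)$ in $C^\infty_{\rm loc}$, for constants $\vartheta,\eta,x_\star$ with $\vartheta=0$ or $\eta=1$.
\end{itemize}

Fix $n$ and let $N\to\infty$. All estimates will be uniform in $z_0\in\Sigma_n$. Since $a$ is the square of a smooth function and $s^2\ge2\kappa Na$, we have
$$|Da|\le C_n\sqrt a\le C_nN^{-1/2}s.$$
So the function $Na/s_0$ of $x$ has gradient $O(N^{-1/2})$ at the origin, and its higher derivatives are $O(N^{-1})$. The $x$-derivatives of $\kappa/s_0$, $\eta$, $\log\Omega_\Phi$ and $A_f/s_0$ are $O(N^{-1})$. It follows that $Na/s_0$, $s/s_0$, $\delta/\delta_0$, $\vartheta$, $\eta$ and $A_f/s_0$ differ from their values at $x=0$ by $O(N^{-1/2})$, in every $C^k$ on compact sets.

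The second property in Proposition \ref{background} holds on a neighborhood of $\Sigma_n\cap\{a=0\}$. On the rest of $\Sigma_n$ we have $s\ge Na\to\infty$ uniformly. Hence for large $N$,
$$|A_f/s-\cos\vartheta\,B_\star|\le\epsilon_n\quad\text{on }\Sigma_n.$$
By the first property, the tensor $\tilde H=N^2s_0^{-2}H_f$ satisfies
$$|\tilde H-(Na/s_0)^2H_\star|\le\epsilon_n(Na/s_0)^2.$$
Its $x$-derivatives of order three and higher are $O(N^{-1})$, because $s_0\geq\min\kappa$.

Now choose $N_n$ so that all these $O(\cdot)$ terms, and the remainder in Lemma \ref{blowup}, are at most $1/n$ in $C^n$ on the ball of radius $n$. Given $z_n$, pass to a subsequence along which $\vartheta(z_n)$, $\eta(z_n)$ and $N_n\Phi(z_n)$ modulo $4\pi\mathbb{Z}^2$ converge. Then $A_f/s_0\to\cos\vartheta\,B_\star$ in $C^\infty_{\rm loc}$. Also $\tilde H\to\sin^2\vartheta\,H_\star$ locally uniformly, and hence in $C^\infty_{\rm loc}$ by interpolation. Since $\delta_0\to0$, Lemma \ref{blowup} gives $\sigma_{n,z_n}\to\sigma^\vartheta$. The convergence of $u_n\circ\pi_0$ follows from the smoothness of the periodic family. The closed condition ``$\vartheta=0$ or $\eta=1$'' holds at every point of $\Sigma$, so it holds in the limit. This proves $(\ast)$.

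By Proposition \ref{periodic}, every limit in $(\ast)$ is a regular solution of the model problem.

\step{Step 3: Removing the error}
Measure distances near $\Sigma_n$ in the flat metric $N^2|d\Phi|^2$, and choose a maximal $\frac12$-separated set of centers in $\Sigma_n$. Divide the centers into classes, so that centers in the same class are more than $4$ apart. The number of classes can be bounded independently of $n$. Fix $\zeta\in C_c^\infty(B_1)$ equal to one on $\overline B_{1/2}$, and let $\zeta_z$ be the corresponding function about the center $z$.

For a center $z$ of the first class, consider the equation
\begin{equation}\label{patch}
\G_{\sigma_{n,z}}(u_n\circ\pi_0+v)=(1-\zeta)\,\G_{\sigma_{n,z}}(u_n\circ\pi_0),\qquad v\in C_c^\infty(B_2,\R^4).
\end{equation}
Let $d_{n,z}$ be the infimum of $\sum_k2^{-k}\min(1,\|v\|_{C^k})$ over its solutions, with $d_{n,z}=\infty$ if there is none. We claim that $\max_zd_{n,z}\to0$. Otherwise there is a subsequence with centers $z_n$ along which $d_{n,z_n}$ is bounded away from zero. We may assume the convergence in $(\ast)$. Then $E_n=-\zeta\,\G_{\sigma_{n,z_n}}(u_n\circ\pi_0)$ tends to zero in $C_c^\infty(B_2)$. Theorem \ref{open} gives $d_{n,z_n}\to0$, a contradiction.

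So for large $n$ we can solve (\ref{patch}) at all centers of the first class, with solutions tending to zero smoothly and uniformly in $z$. Their supports in $\Sigma$ are disjoint, and we add them all to $u_n$. By (\ref{chart}), this multiplies the error $F[u_n]^\star g-\gamma$ by the product of the functions $1-\zeta_z$ over the class. The new sequence still satisfies $(\ast)$, so we may treat the other classes in turn.

At the end, the original error has been multiplied by $\prod_z(1-\zeta_z)$ over all the centers. This product vanishes on $\Sigma_n$, and the original error vanishes outside $\Sigma_n$. The resulting map $F[u]$ is therefore isometric. Moreover $u$ is bounded in $C^1$ in the coordinates $x$, uniformly in $n$. So $F[u]$ is a displacement of $f$ of size at most $C\epsilon_n+C_n/N$ and height at most $C_n/N$. Since $N_n$ may be taken as large as we wish, the theorem follows.
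\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem \ref{T1}]
The metrics $\gamma_t=(1-t)f^\star g+t\gamma$, $t\in[0,1]$, are uniformly equivalent to $\gamma$. For large $n$ we construct displacements $f=f_{n,0},f_{n,1},\dots,f_{n,n}$ with
$$|f_{n,k}^\star g-\gamma_{k/n}|_\gamma\le1/n.$$
Given $f_{n,k}$, apply Lemma \ref{nash} to $S=\gamma_{(k+1)/n}-f_{n,k}^\star g$. Then $|S|_\gamma\le C/n$, and the new error is at most $C'/n^2\le1/n$, with $C,C'$ independent of $n,k$.

Now apply Theorem \ref{main} to $f_n=f_{n,n}$, and fix a large $n$. We obtain a smooth isometric $F$ from $f$ by finitely many displacements, each of which satisfies (D1). So $F$ is joined to $f$ through spacelike immersions, and through spacelike embeddings if $f$ is an embedding. Taking all the heights small keeps $F$ in the given $C^0$ neighborhood.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
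A small coordinate ball in the given open set is a spacetime, and it contains a spacelike three dimensional ball. Every closed orientable surface embeds in the latter. Apply Theorem \ref{T1} within the coordinate ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $f$ be a $C^1$ isometric immersion, and choose smooth $f_n\to f$ in $C^1$. Then $f_n^\star g\to\gamma$ uniformly, and Theorem \ref{main} gives smooth isometric immersions $F_n$.

Fix a compact neighborhood of the 1-jets of $f$ which consists of spacelike jets. The standard frames of maps with jets in this neighborhood are uniformly bounded. The only other frame we use is the one in Proposition \ref{background}. On the annuli, it is obtained from a frame $(\partial_p,\partial_q)+o(1)$ by the boost $b$, whose upper and lower bounds do not depend on $n$. So it is uniformly bounded there, and can be extended with uniform bounds.

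The total size of the displacements tends to zero. By (D2) and induction along the chain, for large $n$ all the intermediate maps have jets in our neighborhood, and $F_n\to f$ in $C^1$. The last assertion holds because embeddings are open in $C^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By the Nash-Kuiper theorem \cite{N1,Ku}, a closed Riemannian surface that embeds smoothly in $\R^3$ has a $C^1$ isometric embedding $h_\infty$ into $\R^3$. Theorem \ref{T2} gives smooth isometric maps $(t_n,h_n):\Sigma\to\R^{3,1}$ converging in $C^1$ to $(0,h_\infty)$. For large $n$, the maps $h_n$ are embeddings with uniformly Lipschitz inverses. So the supremum and the Lipschitz constant of $t_n\circ h_n^{-1}$ on $h_n(\Sigma)$ are at most some $\epsilon_n\to0$.

Extend this function to a compactly supported function $t'$ on $\R^3$, for which both quantities are at most $C\epsilon_n$. On a tubular neighborhood of $h_n(\Sigma)$ of small width $r$, the extension $t''$ by nearest point projection is smooth, with $|Dt''|\le C\epsilon_n$. It differs from the mollification of $t'$ at scale $r$ by at most $C\epsilon_nr$. Joining these two functions by a cutoff with gradient at most $C/r$ gives $t\in C_c^\infty(\R^3)$, with $t\circ h_n=t_n$ and $\|t\|_{C^1}\le C\epsilon_n$. For large $n$ this is less than $\epsilon$. The graph of $t$ over the compact region with boundary $h_n(\Sigma)$ is then the required spacelike hypersurface.
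\end{proof}

\end{document}
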